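\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MI}{\mathcal I}
\newcommand{\HH}{\mathsf H}
\newcommand{\hF}{h^{\mathrm{Furst}}}
\newcommand{\hRW}{h^{\mathrm{RW}}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{D_{KL}}

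\title[Furstenberg entropy of nonlinear iterated function systems]{Furstenberg entropy of nonlinear iterated function systems: the exact overlaps conjecture for algebraic maps and its failure for smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Furstenberg entropy of the stationary measure of every finite family of algebraic contractions of an interval with no common fixed point. It is the minimum of the random walk entropy $h$ and the contraction rate $\chi$, so the measure has dimension $\min\{1,h/\chi\}$. No separation condition and no arithmetic condition on the coefficients is assumed. For real analytic contractions we prove the same formula under doubly exponential separation.

We also show that the formula fails for $C^\infty$ contractions, even if distinct words of equal length take distinct values at every point of the attractor.
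\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}

This paper has two aims. The first is to evaluate the Furstenberg entropy of nonlinear iterated function systems on an interval in the presence of arbitrary overlaps. We do so for all systems of algebraic maps, and for all real analytic systems that satisfy a very weak separation condition. The second is to show that the resulting formula is false for systems that are merely smooth.

\subsection{The exact overlaps conjecture}
Let $\mu$ be the stationary measure of a finite family of smooth contractions of an interval, chosen with probabilities $p$. By the work of Feng and Hu \cite{FH}, $\mu$ is exact dimensional and its dimension is the Furstenberg entropy $\hF$ divided by the contraction rate $\chi$. Brown and Rodriguez Hertz \cite{BRH} recently extended exact dimensionality, together with a Ledrappier--Young-type formula for $\hF$, to nonconformal systems in all dimensions.

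These formulas trade one unknown for another. The Furstenberg entropy equals $H(p)$ minus a conditional entropy that measures the overlaps \cite[Claims 2.13--2.14]{BRH}, and this conditional entropy is defined in terms of $\mu$ itself. There are two obvious upper bounds for $\hF$. One is $\chi$, because the dimension is at most $1$. The other is the random walk entropy $\hRW$, which accounts for the relations in the semigroup. The exact overlaps conjecture, in its entropy form, asserts that there is no further obstruction:
\begin{equation}\label{eq:main}
\hF=\min\{\hRW,\chi\},\qquad\text{equivalently}\qquad \dim\mu=\min\{1,\hRW/\chi\}.
\end{equation}
For affine maps, Hochman \cite{Hoc} proved \eqref{eq:main} under exponential separation. After progress by Varj\'u \cite{Var}, Rapaport \cite{Rap1} and others, the affine case was settled in the recent preprint \cite{OAI}.

\subsection{Nonlinear systems}
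Nonlinear maps usually generate a semigroup that lies in no finite dimensional Lie group. The strongest theorem we know in this setting is due to Rapaport \cite{Rap2}. It gives \eqref{eq:main} for real analytic systems in which distinct words of length $n$ are at least $e^{-Cn}$ apart.

Theorem~\ref{thm:alg} below proves \eqref{eq:main} with no separation hypothesis for all polynomial, rational and, more generally, algebraic maps. Theorem~\ref{thm:an} proves it for real analytic maps with $e^{-Cn}$ replaced by $\exp(-e^{Cn})$, and it permits exact overlaps. Theorem~\ref{thm:smooth} gives a $C^\infty$ system without exact overlaps for which \eqref{eq:main} fails. We do not settle the case of real analytic systems with no separation hypothesis at all.

\subsection{Method}
We use no inverse theorem for entropy. Instead, the nonlinearity of the system provides a transversality parameter.

Suppose that $\dim\mu<1$ and that two words $u,u'$ give nearly equal maps. Follow them by a common random word, and pull the difference of the two maps back by that word. The result is close to a translation, whose size is governed by the derivative of the random word. For a nonlinear system this derivative has a bounded density down to exponentially small scales. Hence the translation moves a thin set of positive $\mu$-measure off itself. A typical point of $\mu$ therefore tells $u$ from $u'$, however close the two maps are. This contradicts the formula $\dim\mu=\hF/\chi$, which says that almost no information about a word is available below its own scale. Algebraicity, or separation, enters only in the approximation by a translation.

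\subsection{Brief outline of paper}
In \S\ref{sec:results} we state our results and compare them with the literature. In \S\ref{sec:red} we reduce the positive results to one technical statement, Theorem~\ref{thm:tech}. The preparatory lemmas are in \S\ref{sec:prep}, and the proof of Theorem~\ref{thm:tech} is in \S\ref{sec:proof}. The smooth example is constructed in \S\ref{sec:smooth}.

\section{Formulation of results for contracting IFSs}\label{sec:results}

\subsection{Standing assumptions}\label{ss:standing}
Let $I=[0,1]$ and let $A$ be a finite set. Throughout, $\Phi=\{f_a\}_{a\in A}$ is a family of maps $f_a\colon I\to I$ and $p=(p_a)_{a\in A}$ is a positive probability vector. We assume:
\begin{enumerate}
\item (Contraction.) Each $f_a$ is $C^2$, and $0<|f_a'|<1$ on $I$.
\item (Nondegeneracy.) The maps $f_a$ have no common fixed point.
\end{enumerate}
Let $K$ be the attractor and let $\mu=\sum_a p_a(f_a)_*\mu$ be the stationary measure. For a word $u=a_1\cdots a_n$ write $f_u=f_{a_1}\circ\dots\circ f_{a_n}$ and $p_u=p_{a_1}\cdots p_{a_n}$. A \textbf{random word} of length $n$ has law $(p_u)_{u\in A^n}$. We write $\log$ for the logarithm in base $2$ and $\ln$ for the natural one.

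\subsection{Entropies and dimension}
Write $H$ for Shannon entropy and $\MI(\cdot\,;\cdot)$ for mutual information. Let $a\sim p$ and $y\sim\mu$ be independent, and let $u$ be a random word of length $n$. The \textbf{contraction rate}, the \textbf{Furstenberg entropy} and the \textbf{random walk entropy} are
\[
\chi=-\EE\log|f_a'(y)|,\qquad \hF=\MI(a;f_a(y)),\qquad \hRW=\lim_{n\to\infty}\tfrac1nH(f_u).
\]
Here $H(f_u)$ is the entropy of the random map $f_u$, so $\hRW=H(p)$ if $\Phi$ generates a free semigroup. Since the maps are injective, the chain rule gives
\begin{equation}\label{eq:chain}
\MI(u;f_u(y))=n\hF .
\end{equation}
In particular $\hF\le\hRW$. We use the following known result.

\begin{theorem}[{\cite[Thm.~2.8]{FH}; \cite[Claim 2.13]{BRH}}]\label{thm:FH}
Under assumption \textup{(1)}, $\mu$ is exact dimensional, and its dimension is $\delta:=\hF/\chi$.
\end{theorem}

\subsection{Algebraic and analytic systems}
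A map $f\colon I\to I$ is \textbf{algebraic} if it is real analytic near $I$ and $P(x,f(x))\equiv0$ for some nonzero polynomial $P$. The coefficients of $P$ are arbitrary real numbers.

\begin{theorem}[Algebraic systems]\label{thm:alg}
Assume \S\ref{ss:standing}. If every $f_a$ is algebraic, then
\[
\hF=\min\{\hRW,\chi\}\qquad\text{and}\qquad\dim\mu=\min\{1,\hRW/\chi\}.
\]
\end{theorem}

\begin{theorem}[Analytic systems]\label{thm:an}
Assume \S\ref{ss:standing} and that every $f_a$ is real analytic near $I$. Suppose there is $C>0$ such that, for infinitely many $n$,
\begin{equation}\label{eq:sep}
\sup_I|f_u-f_{u'}|\ge\exp(-e^{Cn})\quad\text{for all $u,u'\in A^n$ with $f_u\ne f_{u'}$.}
\end{equation}
Then the conclusion of Theorem~\ref{thm:alg} holds.
\end{theorem}

The \textbf{conformal dimension} $s(\Phi)$ is the zero of $s\mapsto\lim_n\frac1n\log\sum_{u\in A^n}\|f_u'\|_\infty^s$.

\begin{corollary}\label{cor:set}
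Assume \S\ref{ss:standing} and that every $f_a$ is algebraic. Then either $f_u=f_{u'}$ for two distinct words $u,u'$, or
\[
\dim_HK=\min\{1,s(\Phi)\}.
\]
\end{corollary}

\begin{example}[Random nested radicals]
Let $c_a\ge1$, $a\in A$, be at least two distinct real numbers. Let $\mu$ be the law of
\[
\sqrt{c_{a_1}+\sqrt{c_{a_2}+\sqrt{c_{a_3}+\cdots}}}\,,
\]
where the $a_i$ are independent with law $p$. The maps $f_a(x)=\sqrt{c_a+x}$ generate a free semigroup. Indeed, for $u=a_1\cdots a_n$ the inverse of $f_u$ is a polynomial of degree $2^n$ whose coefficient of $x^{2^n-2}$ is $-2^{n-1}c_{a_1}$. Thus $f_u$ determines $a_1$, and by induction it determines $u$. So for every choice of the $c_a$ and of $p$,
\[
\dim\mu=\min\Bigl\{1,\ H(p)\Big/\!\int\log(2x)\,d\mu(x)\Bigr\}.
\]
\end{example}

\subsection{Failure for smooth systems}
Two smooth maps can agree on most of the attractor without being equal. To be meaningful, a smooth counterexample should therefore exclude coincidences pointwise.

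\begin{theorem}[Smooth systems]\label{thm:smooth}
There is a family of five $C^\infty$ maps satisfying \S\ref{ss:standing}, with $f_a'=1/6$ on $K$, that has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $y\in K$ and every $n$, the $5^n$ points $f_u(y)$, $u\in A^n$, are distinct.
\item For the uniform vector $p$, we have $\dim\mu<\log5/\log6=\hRW/\chi<1$.
\end{enumerate}
\end{theorem}

\subsection{Main technical theorem}

\begin{definition}
The system $\Phi$ is \textbf{uniformly nonlinear} if there is $c>0$ such that for all large $n$ some pair $u,u'\in A^n$ satisfies
\[
\bigl|f_u''/f_u'-f_{u'}''/f_{u'}'\bigr|\ge c\quad\text{on }I .
\]
The system $\Phi$ is \textbf{tame} if there are $C>0$ and an infinite set $\mathcal N\subset\N$ with the following property. Let $n\in\mathcal N$ and $u,u'\in A^n$, and suppose $F=f_u-f_{u'}\not\equiv0$. Then there is a nonempty set $Z\subset\R$ of at most $2^{Cn}$ points such that
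\[
F(y)\neq0\quad\text{and}\quad|F'(y)/F(y)|\le 2^{Cn}/\dist(y,Z)\qquad\text{for all }y\in I\sm Z.
\]
\end{definition}

The first condition is the usual uniform nonintegrability (UNI) condition.

\begin{theorem}\label{thm:tech}
Assume \S\ref{ss:standing}. If $\Phi$ is uniformly nonlinear and tame, then $\hF=\min\{\hRW,\chi\}$.
\end{theorem}

\subsection{Relationship to prior results and comments on hypotheses}

\subsubsection{Results that we use}
Besides Theorem~\ref{thm:FH} and classical facts, we quote two theorems. The first is a spectral gap estimate in the tradition of Dolgopyat \cite{Dol} and Naud \cite{Nau}. It was proved for overlapping systems by Baker and Sahlsten, and independently by Algom, Rodriguez Hertz and Wang. We state only the weak form that we need. For $b\in\R$ put
\[
\mathcal L_b\phi=\sum_ap_a\,e^{ib\log|f_a'|}\,\phi\circ f_a .
\]

\begin{theorem}[{\cite[Thm.~1.1]{BS}; see also \cite{ARW}}]\label{thm:gap}
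Assume \S\ref{ss:standing} and that $\Phi$ is uniformly nonlinear. There are $C,b_0>0$ and $0<\varrho<1$ such that
\[
\|\mathcal L_b^m\phi\|_\infty\le C|b|^C\varrho^m\|\phi\|_{C^1}\qquad\text{for all $|b|\ge b_0$, $m\ge1$ and $\phi\in C^1(I)$.}
\]
\end{theorem}

\begin{theorem}[\cite{OAI}]\label{thm:affine}
For every finite family of affine contractions $x\mapsto r_ax+t_a$ of $\R$ with $0<|r_a|<1$, and every probability vector, $\dim\mu=\min\{1,\hRW/\chi\}$.
\end{theorem}

We use Theorem~\ref{thm:affine} only for systems that are analytically conjugate to affine ones. For all other systems our proofs are independent of it.

\subsubsection{Earlier nonlinear results}
Formula \eqref{eq:main} was known for almost every parameter in transversal families; see for example \cite{SSU}. Hochman and Solomyak \cite{HS} proved it for M\"obius maps under a Diophantine condition. As noted above, Rapaport \cite{Rap2} proved it for exponentially separated analytic systems, and B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} showed that such systems are generic. Exponential separation does not follow from the absence of exact overlaps, even for affine maps \cite{Bak,BK}. As far as we know, \eqref{eq:main} had not been proved without a separation or genericity hypothesis for polynomial, rational or algebraic systems.

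\subsubsection{Origins of the arguments}
The transversality estimate in \S\ref{ss:trans} is modeled on Kaufman's proof of Marstrand's projection theorem \cite{Kau}. Lemma~\ref{lem:thin} is a variant of Hochman's uniform entropy dimension. Inequality (II) in \S\ref{sec:proof} is a $C^2$ counterpart of the entropy estimates of \cite{Hoc,Rap2}, with a different proof. The dichotomy in Lemma~\ref{lem:dich} is known (compare \cite{ARW,BKT}), and the bound for algebraic functions in Lemma~\ref{lem:tame} is in the spirit of \cite{RY}. The example in \S\ref{sec:smooth} combines Rokhlin towers with a Liouville-type scheme of successive perturbations, as in \cite{Bak,BK}.

\subsubsection{On the hypotheses}
Nondegeneracy is needed, since a common fixed point makes $\mu$ a Dirac mass while $\hRW$ may be positive. The example of Theorem~\ref{thm:smooth} is not uniformly nonlinear. We do not know whether tameness can be dropped from Theorem~\ref{thm:tech}, even for analytic maps.

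\section{Reduction to the main technical theorem}\label{sec:red}

In this section the maps $f_a$ are real analytic. Let $\Omega$ be the $r$-neighborhood of $I$ in $\C$. We take $r<1$ so small that each $f_a$ is holomorphic near $\overline\Omega$ with $0<|f_a'|<1$ there. Then $f_a(\Omega)\subset\Omega$.

\begin{lemma}\label{lem:dich}
Either $\Phi$ is uniformly nonlinear, or an analytic diffeomorphism conjugates all the maps $f_a$ to affine contractions.
\end{lemma}

\begin{proof}
Put $N_u=f_u''/f_u'$, so that
\begin{equation}\label{eq:cocycle}
N_{uw}=(N_u\circ f_w)\,f_w'+N_w .
\end{equation}
For a left-infinite word $\omega=\cdots a_{-2}a_{-1}$, the functions $N_{a_{-n}\cdots a_{-1}}$ therefore converge uniformly on $\Omega$ to a holomorphic function $N_\omega$. Identity \eqref{eq:cocycle} remains true with $\omega$ in place of $u$.

Suppose that $N_\omega=N$ does not depend on $\omega$. Choose a diffeomorphism $\zeta$ of $I$ onto an interval with $\zeta''/\zeta'=N$. By \eqref{eq:cocycle}, $(\zeta\circ f_a)''/(\zeta\circ f_a)'=N$. Hence $\zeta\circ f_a$ is an affine function of $\zeta$. Its slope is the derivative of $f_a$ at its fixed point.

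Suppose instead that $N_\omega\not\equiv N_{\omega'}$. By nondegeneracy $K$ is infinite, so $N_\omega-N_{\omega'}$ is nonzero at some point of $K$. It is then nonzero on $f_w(I)$ for some word $w$. By \eqref{eq:cocycle}, $N_{\omega w}-N_{\omega'w}$ has no zero in $I$. For $n$ large, the last $n$ letters of $\omega w$ and of $\omega'w$ give the required pair of words.
\end{proof}

\begin{lemma}\label{lem:tame}
If every $f_a$ is algebraic, or if \eqref{eq:sep} holds for infinitely many $n$, then $\Phi$ is tame.
\end{lemma}

\begin{proof}
Let $u,u'\in A^n$ and $F=f_u-f_{u'}\not\equiv0$. We may assume $F$ is not constant.

Suppose first that each $f_a$ satisfies an irreducible polynomial equation of degree at most $D$. Consider the chain of $2n+1$ holomorphic functions
\[
f_u,\ \dots,\ x,\ \dots,\ f_{u'}
\]
on $\Omega$ given by the suffixes of $u$ and $u'$. Let $\mathbb K$ be the field they generate over $\C$. Each function in the chain has degree at most $D$ over the field generated by either of its neighbors. Hence $\mathbb K$ has degree at most $D^{2n}$ over $\C(f_u)$ and over $\C(f_{u'})$. It follows that $F$ has at most $\ell=2D^{2n}$ poles, counted with multiplicity, on the compact Riemann surface of $\mathbb K$. Distinct points of $\Omega$ give distinct points of this surface. So $F$ takes each value at most $\ell$ times in $\Omega$.

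Let $Z$ consist of $0$ and the real parts of the zeros of $F$ in $\Omega$. For $y\in I\sm Z$, the disc of radius $\rho=r\dist(y,Z)$ about $y$ lies in $\Omega$ and contains no zero of $F$. By Bloch's theorem, its image under a branch of $\ln F$ contains a disc of radius $c\rho|F'(y)/F(y)|$, where $c>0$ is absolute. This radius is at most $\pi\ell$. Otherwise the image would contain $\ell+1$ points that are congruent modulo $2\pi i$. Thus $|F'(y)/F(y)|\le C\ell/\dist(y,Z)$.

Now suppose $|F(y_0)|\ge e^{-\ell}$, where $y_0\in I$ and $\ell=e^{Cn}$. Let $\psi$ be a Riemann map from the unit disc onto $\Omega$ with $\psi(0)=y_0$. There is $r_1<1$, independent of $y_0$, such that $\psi^{-1}(I)\subset\{|\zeta|\le r_1\}$. Put $r_2=(1+r_1)/2$. On $\{|\zeta|\le r_2\}$ the map $\psi$ is bi-Lipschitz, uniformly in $y_0$.

The function $G=F\circ\psi$ is bounded by the diameter of $\Omega$. By Jensen's formula it has $O(\ell)$ zeros $\zeta_j$ in $\{|\zeta|<r_2\}$. Divide $G$ by the Blaschke product for this disc with these zeros, and apply the Borel--Carath\'eodory inequality to the logarithm of the quotient. This gives
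\[
|G'/G|\le\sum_j|\zeta-\zeta_j|^{-1}+O(\ell)\qquad\text{for }|\zeta|\le r_1.
\]
So we may take for $Z$ the point $0$ together with the real parts of the points $\psi(\zeta_j)$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:alg} and~\ref{thm:an}]
By Theorem~\ref{thm:FH} the two formulas are equivalent. If $\Phi$ is uniformly nonlinear, apply Lemma~\ref{lem:tame} and Theorem~\ref{thm:tech}. Otherwise apply Lemma~\ref{lem:dich} and Theorem~\ref{thm:affine}. A smooth conjugacy does not change $\dim\mu$, $\chi$ or $\hRW$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:set}]
Assume the semigroup is free. The bound $\dim_HK\le\min\{1,s(\Phi)\}$ is standard. Define $s_n$ by $\sum_{u\in A^n}\|f_u'\|_\infty^{s_n}=1$. Then $s_n\ge s(\Phi)$ by submultiplicativity. Apply Theorem~\ref{thm:alg} to $\{f_u\}_{u\in A^n}$ with the weights $\|f_u'\|_\infty^{s_n}$, and let $\chi_n$ be the resulting contraction rate. By bounded distortion the entropy of these weights is at least $s_n(\chi_n-C)$. Since $\chi_n\to\infty$, the lower bound follows.
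\end{proof}

\section{Preparatory lemmas}\label{sec:prep}

In \S\S\ref{sec:prep}--\ref{sec:proof} we assume that $\Phi$ is uniformly nonlinear and that $\delta<1$. Constants denoted by $C$ or implicit in $O(\cdot)$ depend only on $\Phi$ and $p$.

\subsection{Conventions and standard facts}
For $x\in\R$ and $t\in\N$ write $[x]_t=\lfloor2^tx\rfloor$. If $x\sim\mu$, exact dimensionality gives
\begin{equation}\label{eq:entdim}
H([x]_t)=\delta t+o(t).
\end{equation}
We use bounded distortion in the form
\begin{equation}\label{eq:dist}
\bigl|\log|f_w'(y)|-\log|f_w'(y')|\bigr|\le C|y-y'|\qquad\text{for all words $w$ and $y,y'\in I$.}
\end{equation}
A word $w$ of length $\ell$ is \textbf{$\sigma$-typical} if $\bigl|\log|f_w'|+\ell\chi\bigr|\le\sigma$ on $I$. Fix $c,c'>0$. By the ergodic theorem and \eqref{eq:dist}, a random word of length $\ell\le c'n$ is $cn$-typical with probability $1-o(1)$ as $n\to\infty$, uniformly in $\ell$.

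There is $\alpha>0$ such that, for every interval $J$ and a random word $w$ of length $\ell$,
\begin{equation}\label{eq:frost}
\PP\bigl(f_w(I)\cap J\ne\emptyset\bigr)\le C(|J|+2^{-\ell})^\alpha .
\end{equation}
Indeed, by nondegeneracy there are words $v,v'$ of some common length $k$ with $f_v(I)\cap f_{v'}(I)=\emptyset$. If $w'$ has length $jk$ and $|J|\le C^{-j-1}$, then $J$ meets at most one of $f_{w'v}(I)$ and $f_{w'v'}(I)$. So each further block of $k$ letters reduces the probability by a definite factor. In particular $\mu$ has no atoms. The proof of \eqref{eq:frost} uses only \S\ref{ss:standing}.

\subsection{Information below the scale of a word}

\begin{lemma}\label{lem:noinfo}
There is a sequence $\epsilon_k=o(k)$ with the following property. Let $w$ be a random word of length $k$, let $y\sim\mu$ be independent of $w$, and put $x=f_w(y)$. Let $S$ be a function of $w$ such that $S(w)=S(w')$ implies $|f_w(0)-f_{w'}(0)|\le2^{-k\chi}$. Then
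\[
\MI(w;x\mid S)\le\epsilon_k .
\]
\end{lemma}

\begin{proof}
Put $t=\lfloor k\chi\rfloor$ and fix $\epsilon>0$. If $w$ is $\epsilon k$-typical, then $S$ confines $[x]_t$ to $O(2^{\epsilon k})$ values. Hence $H([x]_t\mid S)\le\epsilon k+o(k)$, uniformly in $S$. By \eqref{eq:entdim} and Theorem~\ref{thm:FH},
\[
\MI(S;x)\ge H([x]_t)-H([x]_t\mid S)\ge k\hF-\epsilon k-o(k).
\]
By \eqref{eq:chain}, $\MI(w;x\mid S)=k\hF-\MI(S;x)$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Thin sets at every scale}
Put $\delta'=(1+\delta)/2<1$.

\begin{lemma}\label{lem:thin}
There is $\eta>0$ such that for all large $\ell\in\N$ and \emph{every} $t\in\N$ there is a Borel set $Y(t,\ell)\subset I$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mu(Y(t,\ell))\ge\eta$.
\item Each dyadic interval of length $2^{-t}$ meets $Y(t,\ell)$ in a set covered by at most $2^{\delta'\ell}$ dyadic intervals of length $2^{-t-\ell}$.
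\end{enumerate}
\end{lemma}

\begin{proof}
For $x\sim\mu$ put $\Delta(t)=H([x]_{t+\ell}\mid[x]_t)$. Let $s>t$. Append random letters to a word $w$ until $\|f_w'\|_\infty\le2^{t-s}$ for the first time. If $y\sim\mu$ is independent of $w$, then $x=f_w(y)$ has law $\mu$. By \eqref{eq:dist}, $|f_w'|$ is within a bounded factor of $2^{t-s}$ on $I$. Therefore
\[
\Delta(s)\ge H([x]_{s+\ell}\mid[x]_s,w)\ge\Delta(t)-C .
\]
By \eqref{eq:entdim}, the averages of $\Delta(s)$ over $s=t+\ell,t+2\ell,\dots$ converge to $\delta\ell$. So $\Delta(t)\le\delta\ell+C$.

Let $Q_t(x)$ be the dyadic interval of length $2^{-t}$ containing $x$, and set
\[
Y(t,\ell)=\bigl\{x\in I:\mu(Q_{t+\ell}(x))\ge2^{-\delta'\ell}\mu(Q_t(x))>0\bigr\}.
\]
Then (b) holds. By Markov's inequality, the complement of $Y(t,\ell)$ has measure at most $(\delta\ell+C)/(\delta'\ell)$. Since $\delta<\delta'$, this gives (a).
\end{proof}

\subsection{The distribution of the derivative}

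\begin{lemma}\label{lem:amp}
There is $\kappa>0$ with the following property. Let $w$ be a word, let $y\in I$, and let $v$ be a random word of length $m$. Then for every interval $J$ with $|J|\ge2^{-\kappa m}$,
\[
\PP\bigl(\log|f_{wv}'(y)|\in J\bigr)\le C|J| .
\]
\end{lemma}

\begin{proof}
We may assume $|J|\le1$. The characteristic function of $\log|f_{wv}'(y)|$ at $b$ equals $\mathcal L_b^m\phi_b(y)$, where $\phi_b=e^{ib\log|f_w'|}$. By \eqref{eq:dist}, $\|\phi_b\|_{C^1}\le C(1+|b|)$. Esseen's concentration inequality and Theorem~\ref{thm:gap} bound the probability by
\[
C|J|\int_{|b|\le1/|J|}|\mathcal L_b^m\phi_b(y)|\,db\le C|J|\bigl(1+|J|^{-C}\varrho^m\bigr).
\]
The last factor is bounded if $\kappa$ is small.
\end{proof}

\subsection{Transversality}\label{ss:trans}
Fix an integer $q$ with $(1-\delta')q\ge5$. Given a large integer $L$, we write
\begin{equation}\label{eq:param}
Y_t=Y(t,qL)\qquad\text{and}\qquad m_2=\lceil qL/\kappa\rceil .
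\end{equation}

\begin{proposition}\label{prop:trans}
The following holds for all large $L$. Let $t\ge qL$ be an integer, let $u,u',w$ be words, and let $c\ne0$ be a real number. Suppose that
\begin{equation}\label{eq:const}
|f_u-f_{u'}-c|\le2^{-qL}|c|\quad\text{on }f_w(I).
\end{equation}
Let $\mathcal V\subset A^{m_2}$ be a set of words $v$ for which
\begin{equation}\label{eq:size}
2^{-t-3L}\le|c|/|f_{uwv}'|\le2^{-t}\quad\text{on }I .
\end{equation}
Then
\[
\sum_{v\in\mathcal V}p_v\,\mu\bigl\{y':f_{u'wv}(y')\in f_{uwv}(Y_t)\bigr\}\le2^{-L}.
\]
\end{proposition}

\begin{proof}
Fix $y'\in I$. Suppose that $v\in\mathcal V$ and that $f_{u'wv}(y')=f_{uwv}(y)$ for some $y\in Y_t$. By \eqref{eq:const},
\[
f_{uwv}(y')-f_{uwv}(y)=(f_u-f_{u'})(f_{wv}(y'))=c\,\bigl(1+O(2^{-qL})\bigr).
\]
The mean value theorem and \eqref{eq:size} give
\begin{equation}\label{eq:annulus}
2^{-t-3L-1}\le|y-y'|\le2^{1-t}.
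\end{equation}
Using \eqref{eq:dist} and $t\ge qL$, we then obtain
\[
\log|f_{uwv}'(y')|=\log|c|-\log|y-y'|+O(2^{-qL}).
\]
The points $y\in Y_t$ satisfying \eqref{eq:annulus} lie in at most $5\cdot2^{\delta'qL}$ intervals of length $2^{-t-qL}$. On each of these intervals $\log|y-y'|$ varies by $O(2^{-(q-3)L})$.

Hence $\log|f_{uwv}'(y')|$ belongs to a union of at most $5\cdot2^{\delta'qL}$ intervals of length $C2^{-(q-3)L}$, and this union does not depend on $v$. By Lemma~\ref{lem:amp}, the probability of this event is at most
\[
C2^{(\delta'q-q+3)L}\le C2^{-2L}\le2^{-L}.
\]
Now integrate over $y'$ with respect to $\mu$.
\end{proof}

\section{Proof of the main technical theorem}\label{sec:proof}

\subsection{Key inequalities}
Let $u$ be a random word of length $n$ and let $z\sim\mu$ be independent of $u$. For $s\in\N$ put
\[
\HH_n(s)=H\bigl([f_u(z)]_s\mid z\bigr).
\]
This is nondecreasing in $s$. Under the assumptions of \S\ref{sec:prep} we prove the following.
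\begin{enumerate}[label=(\Roman*)]
\item If $\Phi$ is tame, there is $C_1\in\N$ such that $H(f_u)\le\HH_n(C_1n)+o(n)$ as $n\to\infty$ in $\mathcal N$.
\item For every $C_1\in\N$, we have $\HH_n(C_1n)\le n\hF+o(n)$.
\end{enumerate}

These inequalities imply Theorem~\ref{thm:tech}. If $\delta<1$, they give $\hRW\le\hF$, so $\hF=\hRW<\chi$. If $\delta=1$, then $\hF=\chi\le\hRW$.

In both proofs $u,w,v$ are independent random words of lengths $n,m_1,m_2$, and $y\sim\mu$ is independent of them. We write
\[
k=n+m_1+m_2,\qquad z=f_{wv}(y),\qquad x=f_u(z),\qquad z_0=f_w(0),\qquad V_u=f_u(z_0).
\]
Both $z$ and $x$ have law $\mu$, and $k$ will be at most a constant times $n$. The word $w$ serves to make differences of maps nearly constant, and the word $v$ is the transversality parameter.

\subsection{Proof of inequality (I)}
Let $n\in\mathcal N$ be large. Fix an integer $C_0$, independent of $n$, that is at least the tameness constant and satisfies $\#A\le2^{C_0}$ and $|f_a'|\ge2^{-C_0}$ for all $a$. Put $L=10C_0n$, and define $Y_t$ and $m_2$ by \eqref{eq:param}. We identify two words $u\in A^n$ if they give the same map.

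\subsubsection{Making the differences constant}
The sets $Z$ in the definition of tameness, taken over all pairs $u\ne u'$, contain at most $2^{3C_0n}$ points in total. Put $r=2^{-4C_0n/\alpha}$. Choose $m_1=O(n)$ so large that $2^{-m_1}\le r$ and
\[
|f_w(I)|\le 2^{-C_0n-qL-2}\,r\qquad\text{for all }w\in A^{m_1}.
\]
By \eqref{eq:frost}, with probability $1-o(1)$ the interval $f_w(I)$ is at distance at least $r$ from all these points. Call $w$ \textbf{good} if this holds and $w$ is $n$-typical. For good $w$ we integrate the bound on $F'/F$ and find, for all $u\ne u'$,
\begin{equation}\label{eq:I1}
V_u\ne V_{u'}\quad\text{and}\quad|f_u-f_{u'}-(V_u-V_{u'})|\le2^{-qL}|V_u-V_{u'}|\ \text{ on }f_w(I).
\end{equation}

\subsubsection{Clusters}
Fix a good $w$. Put
\[
s=\lceil(m_1+m_2)\chi\rceil+(q+1)L,\qquad\rho_j=2^{-s-jL},\qquad t_j=(q+j)L .
\]
For $j\ge0$, list the numbers $V_u$ in increasing order and cut the list at every gap longer than $\rho_j$. This defines a partition $\mathcal P_j$ of the words $u$. The partitions $\mathcal P_j$ refine one another, and they eventually consist of singletons. We have $\mathcal P_{j+1}\ne\mathcal P_j$ for at most $2^{C_0n}$ values of $j$.

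Say that $u,u'$ \textbf{split at level $j$} if they lie in one atom of $\mathcal P_j$ and in different atoms of $\mathcal P_{j+1}$. In that case $c=V_u-V_{u'}$ satisfies $\rho_{j+1}<|c|\le2^{C_0n}\rho_j$. If $v$ is $n$-typical, then on $I$
\[
-(q+j+2)L-2n-1\le\log\bigl(|c|/|f_{uwv}'|\bigr)\le-(q+j+1)L+2C_0n+2n .
\]
So \eqref{eq:size} holds with $t=t_j$. There are at most $2^{2C_0n}$ pairs $(u,u')$, and each splits at no more than one level. By \eqref{eq:I1}, Proposition~\ref{prop:trans} and Markov's inequality, with probability $1-o(1)$ the word $v$ satisfies
\begin{equation}\label{eq:I2}
\sum_{j\ge0}\ \sum_{\substack{u,u'\text{ split}\\ \text{at level }j}}\mu\bigl\{y:f_{uwv}(y)\in f_{u'wv}(Y_{t_j})\bigr\}\le2^{-4C_0n}.
\end{equation}
Call the pair $(w,v)$ \textbf{good} if $w$ is good and \eqref{eq:I2} holds. This happens with probability $1-o(1)$.

\subsubsection{Reading the clusters from $x$}
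Condition on a good pair $(w,v)$, and let $P_j$ be the atom of $\mathcal P_j$ containing $u$. Fix $j$ and define
\[
D=\begin{cases}P_{j+1}&\text{if $x\in f_{u'wv}(Y_{t_j})$ for some $u'\in P_{j+1}$,}\\ *&\text{otherwise.}\end{cases}
\]
If $D=*$, then $y\notin Y_{t_j}$. The latter event is independent of $u$ and has probability at most $1-\eta$. Let $\iota\ge0$ be minus the logarithm of the conditional probability of the atom $P_{j+1}$ given $P_j$. By Gibbs' inequality,
\[
H(P_{j+1}\mid P_j,D)\le\EE\bigl[\mathbf 1_{D=*}\,\iota\bigr]\le(1-\eta)\,H(P_{j+1}\mid P_j).
\]

We can guess $D$ from $P_j$ and $x$ as follows. Look for $u'\in P_j$ with $x\in f_{u'wv}(Y_{t_j})$. Return the $\mathcal P_{j+1}$-atom of the first such $u'$, or return $*$ if there is none. The guess is correct unless some such $u'$ lies outside $P_{j+1}$. By \eqref{eq:I2}, this has probability at most $2^{-4C_0n}$. Fano's inequality then gives $H(D\mid P_j,x)\le2^{-2C_0n}$. Hence
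\[
H(P_{j+1}\mid P_j,x)\le(1-\eta)\,H(P_{j+1}\mid P_j)+2^{-2C_0n}.
\]
Sum over the levels $j$ with $\mathcal P_{j+1}\ne\mathcal P_j$. For every good pair $(w,v)$ we obtain
\begin{equation}\label{eq:I3}
\MI(f_u;x\mid P_0)\ge\eta\,H(f_u\mid P_0)-2^{-C_0n}.
\end{equation}

\subsubsection{Conclusion}
Let $S=(w,v,P_0)$ if $(w,v)$ is good, and let $S=(w,v,f_u)$ otherwise. By \eqref{eq:I1}, $S$ determines $f_{uwv}(0)$ up to an error of $2^{C_0n+1}\rho_0\le2^{-k\chi}$. Lemma~\ref{lem:noinfo} and \eqref{eq:I3} give $H(f_u\mid S)=o(n)$. Therefore
\[
H(f_u)\le H(S\mid w,v)+o(n).
\]
The pairs $(w,v)$ that are not good contribute $o(n)$ to $H(S\mid w,v)$. Suppose $(w,v)$ is good and $u,u'$ lie in different atoms of $\mathcal P_0$. Then $|f_u(z)-f_{u'}(z)|>2^{-s-1}$ by \eqref{eq:I1}. So, given $(w,v,y)$, the atom $P_0$ is a function of $[f_u(z)]_{s+1}$. We conclude that $H(S\mid w,v)\le\HH_n(s+1)+o(n)$. Since $s=O(n)$, this proves (I).\qed

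\subsection{Proof of inequality (II)}
Fix $C_1$ and $\epsilon>0$. Let $L=\lfloor\epsilon'n\rfloor$, define $Y_t$ and $m_2$ by \eqref{eq:param}, and put
\[
\Lambda=\lceil m_2\chi\rceil+(2q+4)L .
\]
We fix $\epsilon'>0$ so small that $3\Lambda\le\epsilon n$ for large $n$. For $z\in I$ let
\[
D(z)=\bigl(\sgn f_u',\ [\log|f_u'(z)|]_\Lambda\bigr).
\]
Then $H(D(z)\mid z)\le\Lambda+O(\log n)$. We claim that, uniformly over integers $s$ with $(\chi+\epsilon)n\le s\le C_1n$,
\begin{equation}\label{eq:II}
H\bigl([f_u(z)]_{s+L}\bigm|[f_u(z)]_s,\,D(z),\,z\bigr)=o(n).
\end{equation}

The claim implies (II). Indeed, put $s_0=\lceil(\chi+\epsilon)n\rceil$. By \eqref{eq:entdim}, $\HH_n(s_0)\le\delta s_0+o(n)$. Apply \eqref{eq:II} to the boundedly many values $s=s_0+jL\le C_1n$. The chain rule gives
\[
\HH_n(C_1n)\le\delta s_0+\Lambda+o(n)\le n\hF+2\epsilon n+o(n),
\]
and $\epsilon$ is arbitrary. It remains to prove \eqref{eq:II}.

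\subsubsection{Making the differences constant}
Given $s$, let $m_1$ be the largest integer with $k\chi+(q+1)L\le s$. Then $m_1\chi\ge\Lambda+L$. Write $D_0=D(z_0)$. Call $w$ or $v$ \textbf{good} if it is $(L/10)$-typical. Call a value of $D_0$ \textbf{good} if some $(L/10)$-typical word $u$ attains it. By \eqref{eq:dist}, all words $u$ with a good value of $D_0$ are $(L/9)$-typical. Each of $w$, $v$ and $D_0$ is good with probability $1-o(1)$.

Let $w$ be good, so that $|f_w(I)|\le2^{-m_1\chi+L/10}\le2^{-\Lambda}$. Suppose $u,u'$ have the same good value of $D_0$. By \eqref{eq:dist}, $f_u'/f_{u'}'=1+O(2^{-\Lambda})$ on $f_w(I)$. Integrating from $z_0$, we get
\begin{equation}\label{eq:II1}
|f_u-f_{u'}-(V_u-V_{u'})|\le2^{-(n+m_1)\chi-\Lambda+L}\le2^{-s-(q+1)L}\quad\text{on }f_w(I).
\end{equation}

Condition on $(w,v,y)$ with $w$ good. Then $D(z)$ and $D_0$ determine each other up to $O(1)$ possibilities. Given a good value of $D_0$, \eqref{eq:II1} shows that the same is true of $[f_u(z)]_{s'}$ and $[V_u]_{s'}$, for $s'=s$ and for $s'=s+L$. The remaining cases have probability $o(1)$ and carry conditional entropy at most $L+O(1)$. So the left side of \eqref{eq:II} differs by $o(n)$ from
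\[
\Theta:=H\bigl([V_u]_{s+L}\bigm|[V_u]_s,\,D_0,\,w\bigr).
\]

\subsubsection{A lower bound for the information}
Fix a good $w$, a good value of $D_0$ and a value of $[V_u]_s$. Let $\theta$ be the corresponding conditional law of $u$, and let $\theta_i$ be the conditional probability that $[V_u]_{s+L}=i$. At most $2^L$ of the numbers $\theta_i$ are nonzero.

Let $u,u'$ be in the support of $\theta$, and suppose $c=V_u-V_{u'}$ satisfies $|c|>2^{-s-L}$. Then \eqref{eq:const} follows from \eqref{eq:II1}. If $v$ is good, then $\bigl|\log|f_{uwv}'|+k\chi\bigr|\le L/3$. Since $|c|\le2^{-s}$, condition \eqref{eq:size} holds with $t=qL$. So Proposition~\ref{prop:trans} applies to $u,u'$ and the set of good words $v$.

For fixed $v$, let $\mu_u=(f_{uwv})_*\mu$ and $\bar\mu=\sum_u\theta(u)\mu_u$. The set $E_u=f_{uwv}(Y_{qL})$ has $\mu_u(E_u)\ge\eta$. Testing the Kullback--Leibler divergence on $E_u$ gives
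\begin{equation}\label{eq:II2}
\KL(\mu_u\parallel\bar\mu)\ge-\eta\log\bar\mu(E_u)-1 .
\end{equation}
Let $\EE'$ denote expectation over $v$ conditioned on being good, an event of probability at least $1/2$. Let $i=[V_u]_{s+L}$. The words $u'$ with $|V_u-V_{u'}|\le2^{-s-L}$ have total weight at most $\theta_{i-1}+\theta_i+\theta_{i+1}$. Applying Proposition~\ref{prop:trans} to all the other words $u'$, we find
\[
\EE'\bar\mu(E_u)\le\beta_i:=\theta_{i-1}+\theta_i+\theta_{i+1}+2^{1-L}.
\]
The sum of the $\beta_i$ over the indices with $\theta_i>0$ is at most $5$. By \eqref{eq:II2}, Jensen's inequality and Gibbs' inequality,
\[
\EE'\sum_u\theta(u)\KL(\mu_u\parallel\bar\mu)\ge-\eta\sum_i\theta_i\log\beta_i-1\ge-\eta\sum_i\theta_i\log\theta_i-C .
\]
The sum on the left is the mutual information between $u$ and $x$ under the present conditioning.

\subsubsection{Conclusion}
Let $S=(w,v,D_0,[V_u]_s)$ if $w$, $v$ and $D_0$ are all good, and let $S=(u,w,v)$ otherwise. Averaging the last inequality gives
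\[
\MI(u;x\mid S)\ge\tfrac\eta2\,\Theta-o(n).
\]
By \eqref{eq:II1}, $S$ determines $f_{uwv}(0)$ up to an error of $2^{1-s}\le2^{-k\chi}$. So the left side is $o(n)$ by Lemma~\ref{lem:noinfo}. Thus $\Theta=o(n)$, uniformly in $s$. This proves \eqref{eq:II}, and with it (II) and Theorem~\ref{thm:tech}.\qed

\section{Construction of the smooth example}\label{sec:smooth}

Let $\#A=5$ and let $p$ be uniform. We start from five equal maps and destroy their relations in stages. At each stage after the first, the perturbation acts only on a small proportion of the steps of the walk, so it raises the Furstenberg entropy very little.

\subsection{Admissible systems}
Call $\Phi$ \textbf{admissible} if $f_a(y)=y/6+d_a(y)$ and the following hold:
\begin{enumerate}
\item $d_a$ is $C^\infty$, with $1/4<d_a<3/4$ and $|d_a'|<1/100$;
\item for some $N\in\N$, each $d_a$ is locally constant near $K$, with values there in $6^{-N}\Z$.
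\end{enumerate}
We allow a common fixed point here. For an admissible system $\chi=\log6$. Also $K$ is totally disconnected, because $\max|f_a'|<1/5$. Let $\Pi\colon A^\N\to K$ be the coding map and $\sigma$ the shift.

Say that $\Phi$ is \textbf{$n$-free} if $f_u(y)\ne f_{u'}(y)$ for all $y\in K$ and all distinct words $u,u'$ of equal length at most $n$. This is an open condition, and it is vacuous for $n=0$.

An \textbf{edge} is a pair $(a,y)\in A\times K$, regarded as going from $y$ to $f_a(y)$. We give the set of edges the measure $p\times\mu$. Put $\epsilon_0=1$ and $\epsilon_n=2/n$ for $n\ge2$.

\begin{lemma}\label{lem:marker}
Let $\Phi$ be admissible and $n$-free, where $n=0$ or $n\ge2$. There is a clopen set $B$ of edges, of measure at most $\epsilon_n$, that meets every path of $n+1$ consecutive edges.
\end{lemma}

\begin{proof}
For $n=0$ take all edges. Let $n\ge2$. Then $\Phi$ has no common fixed point, so $\mu$ has no atoms by \eqref{eq:frost}. Put $\pi(y)=6^Ny\bmod1$ and $T(x)=6x\bmod1$. We have $T\pi(f_a(y))=\pi(y)$ on $K$. Hence $\pi\circ\Pi$ intertwines $\sigma$ with $T$, and $\pi_*\mu$ is a nonatomic ergodic $T$-invariant measure.

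Choose a set $E$ with $0<\pi_*\mu(E)<1/(2n)$. Let $\phi(y)\in\Z/n\Z$ be the first time, modulo $n$, at which the $T$-orbit of $\pi(y)$ lies in $E$. Then
\begin{equation}\label{eq:clock}
\phi(f_a(y))=\phi(y)+1
\end{equation}
outside a set of edges of measure less than $1/(2n)$. Approximating in measure, we replace $\phi$ by a locally constant function on $K$ for which \eqref{eq:clock} fails on a set of measure less than $1/n$. After adding a constant to $\phi$ we may assume $\mu(\phi=0)\le1/n$.

Let $B$ consist of the edges $(a,y)$ for which $\phi(y)=0$ or \eqref{eq:clock} fails. Along a path that avoids $B$, the function $\phi$ increases by one at each step and never vanishes at the start of an edge. So such a path has fewer than $n$ edges.
\end{proof}

\subsection{The inductive step}
Let $\psi(\epsilon)=(1+\epsilon)\log(1+\epsilon)-\epsilon\log\epsilon$. This is the largest entropy of a random variable with values in $\{0,1,2,\dots\}$ and mean at most $\epsilon$.

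\begin{proposition}\label{prop:step}
Let $\Phi$ be as in Lemma~\ref{lem:marker} and let $n'>n$. There are admissible $n'$-free systems $\widetilde\Phi$, arbitrarily close to $\Phi$ in the $C^\infty$ topology, with
\[
\hF(\widetilde\Phi)\le\hF(\Phi)+\psi(\epsilon_n).
\]
\end{proposition}

\begin{proof}
Partition $B$ into sets $B_r=\{a_r\}\times K_r$, $1\le r\le R$, where each $K_r$ is clopen in $K$ and has diameter less than $6^{-N-n'}$. Choose $C^\infty$ functions $g_r$ equal to $1$ near $K_r$ and to $0$ near $K\sm K_r$. For a large integer $N'$ put
\[
\xi(a,y)=\sum_{r:\,a_r=a}6^{-N'-rn'}g_r(y),\qquad\widetilde f_a=f_a+\xi(a,\cdot).
\]
As $N'\to\infty$, we have $\widetilde\Phi\to\Phi$ in $C^\infty$ and $\widetilde\Pi\to\Pi$ uniformly. So for large $N'$ the system $\widetilde\Phi$ is admissible, and each of the functions $d_a$ and $g_r$ takes the same value at $\Pi(\omega)$ and at $\widetilde\Pi(\omega)$, for every $\omega$. Write $e_j(\omega)=(\omega_j,\Pi(\sigma^j\omega))$ for $\omega=\omega_1\omega_2\cdots$. It follows that
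\begin{equation}\label{eq:diff}
\widetilde\Pi(\omega)=\Pi(\omega)+\sum_{j\ge1}6^{1-j}\,\xi(e_j(\omega)).
\end{equation}

\emph{The entropy bound.} The sum in \eqref{eq:diff} equals $\sum_\ell X_\ell6^{-\ell}$, where $X_\ell$ counts the pairs $(j,r)$ with $e_j(\omega)\in B_r$ and $N'+rn'+j-1=\ell$. For random $\omega$, each $e_j(\omega)$ has law $p\times\mu$. So $0\le X_\ell\le R$ and $\EE X_\ell\le\epsilon_n$. Now $\lfloor6^m\Pi(\omega)\rfloor$ and $X_1,\dots,X_m$ determine $\lfloor6^m\widetilde\Pi(\omega)\rfloor$ up to a number of possibilities that is bounded independently of $m$. Therefore
\[
H\bigl(\lfloor6^m\widetilde\Pi\rfloor\bigr)\le H\bigl(\lfloor6^m\Pi\rfloor\bigr)+m\psi(\epsilon_n)+O_R(1).
\]
Divide by $m$, let $m\to\infty$ and apply Theorem~\ref{thm:FH}.

\emph{Freeness.} Let $u\ne u'$ be words of length $\ell\le n'$, let $\omega\in A^\N$, and put $y=\Pi(\omega)$. Write $e_j=e_j(u\omega)$ and $e_j'=e_j(u'\omega)$. By \eqref{eq:diff},
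\begin{equation}\label{eq:diff2}
\widetilde\Pi(u\omega)-\widetilde\Pi(u'\omega)=f_u(y)-f_{u'}(y)+\sum_{j=1}^\ell6^{1-j}\bigl(\xi(e_j)-\xi(e_j')\bigr).
\end{equation}
We must show that this is nonzero. For any two words of equal length at most $n'$, the difference of their values at $y$ lies in $6^{-N-n'}\Z$. So if $f_u(y)\ne f_{u'}(y)$, the expression \eqref{eq:diff2} is nonzero once $N'$ is large.

Suppose $f_u(y)=f_{u'}(y)$. Let $j_0$ be the last position at which $u$ and $u'$ differ. Let $j_1\le j_0$ be the largest index such that the suffixes of $u$ and $u'$ starting at $j_1$ send $y$ to the same point. Since $\Phi$ is $n$-free, $j_0-j_1+1>n$. So $e_j\in B_r$ for some $r$ and some $j$ with $j_1\le j\le j_0$. If $j=j_0$, the edges $e_j$ and $e_j'$ have different letters. If $j<j_0$, their initial points are at least $6^{-N-n'}$ apart. In both cases $e_j'\notin B_r$.

The sum in \eqref{eq:diff2} is a combination of the powers $6^{-N'-rn'-j+1}$ with coefficients in $\{0,\pm1\}$. These powers are distinct for distinct pairs $(j,r)$, and we have just found a nonzero coefficient. So the sum is nonzero.
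\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}}
Let $\Phi_0$ consist of five copies of the map $y\mapsto y/6+1/2$. It is admissible, with $\hF(\Phi_0)=0$. We have $\psi(1)=\log4$, and $\psi(\epsilon)\to0$ as $\epsilon\to0$. So we can choose integers $n_0=0$ and $2\le n_1<n_2<\cdots$ with
\[
\sum_{j\ge0}\psi(\epsilon_{n_j})<\log5 .
\]
By Proposition~\ref{prop:step} there are admissible $n_j$-free systems $\Phi_j$ with $\hF(\Phi_{j+1})\le\hF(\Phi_j)+\psi(\epsilon_{n_j})$. Since $n_j$-freeness is an open condition, we can take the successive perturbations so small that $\Phi_j$ converges in $C^\infty$ to a system $\Phi$ that is $n_j$-free for every $j$.

This gives (a), and it shows that $\Phi$ satisfies \S\ref{ss:standing} and has $\hRW=\log5$. The attractors converge in the Hausdorff metric, so $f_a'=1/6$ on $K$ and $\chi=\log6$. The stationary measures converge weakly, and mutual information is lower semicontinuous under weak convergence. Hence
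\[
\hF(\Phi)\le\liminf_{j\to\infty}\hF(\Phi_j)<\log5 .
\]
Theorem~\ref{thm:FH} now gives (b).\qed

\end{document}
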